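\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\dv}{\mathrm{div}}

\begin{document}

\title[Four unknowns and the single-fold DPRM property]{Hilbert's tenth problem in four unknowns and the single-fold DPRM property in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that Hilbert's tenth problem is unsolvable for equations in four unknowns over every global function field, and more generally over every function field over a perfect field of positive characteristic. In geometric terms, no algorithm decides whether a smooth threefold over such a field has a rational point. We also prove that every infinite finitely generated field of positive characteristic has the DPRM property in single-fold form: each listable set is the bijective image of the set of all rational points of a variety. Both results come from simulating a Turing machine by one additive equation whose coefficients depend on Frobenius powers.
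\end{abstract}

\maketitle

\section{Introduction}

\subsection{The DPRM theorem and two refinements}
Davis, Putnam, Robinson and Matiyasevich \cite{DPR,Mat70} proved that the listable subsets of $\N^r$ are exactly the Diophantine ones. Following Pasten \cite{Pasten}, a listable structure in which the same holds is said to have the \emph{DPRM property}. Pasten asked whether any finitely generated field has this property, and he related the question to the number of existential quantifiers in Diophantine definitions.

There are two classical ways to sharpen such a theorem. One can ask how few unknowns suffice for undecidability. One can also ask for \emph{single-fold} definitions, in which the values of the unknowns are unique. Over $\N$ the second problem was raised by Matiyasevich \cite{Mat74} and has recently been solved \cite{OpenAISF}. We study both problems over fields of positive characteristic.

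\subsection{Earlier work}
Hilbert's tenth problem over $\Q$ is now known to be unsolvable \cite{OpenAIQ}, already in $27$ unknowns \cite{Sun}. Moreover, $\Q$ and all other number fields have the DPRM property; see \cite{BB,NF}.

In positive characteristic, unsolvability for $\F_q(t)$ is due to Pheidas \cite{Pheidas} and Videla \cite{Videla}. After several extensions, Eisentr\"ager and Shlapentokh \cite{ES} proved it for all function fields that do not contain $\overline{\F}_p$. Pasten and Vidaux \cite{PV} have recently obtained the DPRM property for global function fields with constant field $\F_q$, $q\equiv 3\bmod 4$. They report that Fehm has independently defined $\F_q[t]$ in $\F_q(t)$ without the congruence condition; see also \cite{Fpt}. The definitions in \cite{PV} use valuation rings, elliptic curves of positive rank and the DPRM theorem over $\N$, and they do not control the number of solutions. We know of no earlier single-fold DPRM theorem over an infinite field.

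\subsection{The number of unknowns}
Our first result is the following.

\begin{theorem}[Four unknowns]\label{ThmFour}
Let $K$ be a finitely generated transcendental extension of a perfect field of characteristic $p>0$, and let $t$ belong to a separating transcendence basis. There is no algorithm for either of the following problems:
\begin{itemize}
\item[(i)] Given $P\in\F_p[t][X_1,X_2,X_3,X_4]$, decide whether $P$ has a zero in $K^4$.
\item[(ii)] Given a smooth, geometrically integral, affine threefold over $\F_p(t)$, decide whether it has a $K$-rational point.
\end{itemize}
\end{theorem}

The theorem applies to all global function fields, and also to fields such as $\overline{\F}_p(t)$, which are excluded in \cite{ES}. Over an algebraic closure of $\F_p(t)$, each of our threefolds is just the product of an affine Fermat curve and $\A^2$. For curves over global fields the problem is expected to be decidable. If so, surfaces are the only remaining case over global function fields.

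\subsection{The single-fold DPRM property}
A finitely generated field has an intrinsic notion of listable set \cite{Pasten}. Our second result describes these sets in positive characteristic.

\begin{theorem}[Single-fold DPRM]\label{ThmSingle}
Let $K$ be an infinite finitely generated field of characteristic $p>0$ and let $S\subseteq K^r$ be listable. There is a polynomial $P$ over $K$, in $r+m$ variables for some $m$, such that for all ${\bf a}\in K^r$
$$
\#\{{\bf x}\in K^m: P({\bf a},{\bf x})=0\}=
\begin{cases}1&\mbox{if }{\bf a}\in S,\\ 0&\mbox{if }{\bf a}\notin S.\end{cases}
$$
\end{theorem}

The DPRM property is a statement about projections of sets of rational points. Theorem \ref{ThmSingle} is a statement about the sets of rational points themselves. For instance, over a global function field there are varieties with infinitely many rational points whose counting function grows as slowly as any prescribed computable function (Corollary \ref{CoroSlow}).

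\subsection{The method}
Let $q$ be a large power of $p$. We study equations of the form
\begin{equation}\label{EqnDigit}
\sum_{d\in\Delta}t^dx_d^q=b+\sum_{d\in\Delta}B_dx_d,
\end{equation}
where $\Delta$ is a set of base $q$ digits and $b,B_d$ are polynomials in $t$. When $\Delta$ is small, the solutions are polynomials. We regard the base $q$ expansion of an exponent as a tape. The equation then says: read the lowest digit $d$, discard it, and write on the remaining digits as instructed by $B_d$. A factor $t^{q^n}$ in $B_d$ writes at a distance of about $n$ cells. This yields a machine with a circular tape, whose length is governed by a point on a curve. Three digits turn out to be enough for universal computation, and this gives the threefolds. Neither the DPRM theorem over $\N$ nor the result of \cite{OpenAISF} is used.

Several ingredients have a history. Equation \eqref{EqnDigit} defines a torsor under a unipotent group of the kind studied by Oesterl\'e \cite{Oesterle}. Abramovich and Voloch \cite{AV} used one-dimensional groups of this kind, and cyclic permutations of the digits of exponents, to obtain curves with many rational points; see also \cite{CUV}. The link between Cartier operators and automata comes from Christol's theorem \cite{Christol}. Storing a computation in the digits of an integer is as in \cite{JM}. Defining Frobenius powers is an idea of Pheidas \cite{Pheidas}; our version uses a twisted Fermat curve, in the spirit of \cite{Voloch}.

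\section{Notation and basic facts}

\subsection{Fields}\label{SecFields}
Let $K$ be as in Theorem \ref{ThmFour}, with separating transcendence basis $t=t_1,\dots,t_s$ over a perfect field $k_1$. Let $k$ be an algebraic closure of $k_1(t_2,\dots,t_s)$ and let $E=Kk$. Thus
$$
\F_p(t)\subseteq K\subseteq E,
$$
and $E$ is a function field in one variable over the algebraically closed field $k$. The extension $E/k(t)$ is separable, and we write $h$ for its degree. We identify places of $E$ with normalized valuations.

\subsection{Digits and Cartier operators}
The letter $q$ denotes a power of $p$. We write $e^{(i)}$ for the coefficient of $q^i$ in the base $q$ expansion of $e\in\N$, and we call $e^{(0)}$ the \emph{last digit}. The \emph{exponents} of a polynomial in $k[t]$ are those of its non-zero monomials.

Each $z\in E$ can be written uniquely as $z=\sum_{d=0}^{q-1}t^d\Lambda_d(z)^q$. The maps $\Lambda_d$ are additive, they preserve $k[t]$, and $\Lambda_d(a^qz)=a\Lambda_d(z)$.

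Let $R$ be the finite set consisting of the poles of $t$ and the zeros of $dt$. For real $m\ge0$, let $\mathcal L(m)$ be the space of those $z\in E$ that have no poles outside $R$ and satisfy $v(z)\ge -m$ for $v\in R$.

\begin{lemma}\label{LemmaCartier}
There is a constant $c$, independent of $q$, such that $\Lambda_d(\mathcal L(m))\subseteq\mathcal L(m/q+c)$ for all $d$ and $m$.
\end{lemma}
\begin{proof}
Let $\mathcal C$ be the $\log_pq$-th iterate of the Cartier operator. Then $\Lambda_d(z)\,dt=\mathcal C(zt^{q-1-d}dt)$. Expansion in a local parameter shows that $v(\mathcal C\omega)+1\ge(v(\omega)+1)/q$. Hence
$$
v(\Lambda_dz)\ge\frac{v(z)+(q-1-d)v(t)+v(dt)+1}{q}-v(dt)-1.
$$
If $v\notin R$ and $v(z)\ge0$, the right-hand side is greater than $-1$. For the places in $R$, take $c=\max_{v\in R}(|v(t)|+|v(dt)+1|)$.
\end{proof}

\subsection{Turing machines as recurrences}\label{SecTM}
Consider a Turing machine that works on an initially blank tape of $N$ cells and can sense the ends of the tape. We allow non-deterministic steps, provided that they change only the state. A configuration is a \emph{row} of $N$ symbols, each of which records the content of a cell and, if the head is there, the state. The alphabet $\Sigma$ contains a blank $0$, a separator $\#$, and a symbol $\iota$ for the initial state on a blank cell.

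Write the successive rows one after another, separated by $\#$. Each symbol and its two neighbours govern the symbol $N+1$ places later. So there is a map $F$ from $\Sigma^3$ to the subsets of $\Sigma$, independent of $N$, such that the branches of the computation correspond bijectively to the maximal sequences with
\begin{equation}\label{EqnRec}
\begin{gathered}
\tau_{-2}=0,\quad\tau_{-1}=\#,\quad\tau_0=\iota,\quad\tau_1=\dots=\tau_{N-1}=0,\\
\tau_{j+N}\in F(\tau_{j-2},\tau_{j-1},\tau_j)\qquad(j\ge0).
\end{gathered}
\end{equation}
We set $F(a,a',a'')=\emptyset$ when $a''$ carries a halting state. For a deterministic machine, all other values of $F$ may be taken to be singletons.

\subsection{Frobenius powers}

\begin{lemma}[A twisted Fermat curve]\label{LemmaFermat}
Fix $\mu\ge1$. Let $Q\equiv1\bmod\mu$ be a sufficiently large power of $p$, and let $\ell=(Q-1)/\mu$. The solutions in $E$ of
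\begin{equation}\label{EqnFermat}
tU^\ell-(t-1)V^\ell=1
\end{equation}
are the pairs $U=\zeta t^u$, $V=\zeta'(t-1)^u$ with $\zeta^\ell=\zeta'^\ell=1$ and $u=(Q^n-1)/\ell$ for some $n\ge0$. For these, $tU^\ell=t^{Q^n}$.
\end{lemma}
\begin{proof}
These pairs are solutions. Conversely, take a solution and put $T=tU^\ell$, so that $T-1=(t-1)V^\ell$. For $\ell>h$ neither $t$ nor $t-1$ is an $\ell$-th power, so $T\notin k$. Write $T=T_1^{p^j}$ with $T_1\notin E^p$. Then
$$
p^j\dv(T_1)\equiv\dv(t),\qquad p^j\dv(T_1-1)\equiv\dv(t-1)\pmod\ell.
$$
Away from the at most $3h$ places where $t\in\{0,1,\infty\}$, the function $T_1$ takes the values $0,1,\infty$ with multiplicities divisible by $\ell$. If $E$ has genus $g$, the Riemann--Hurwitz formula gives
$$
\deg T_1\le 2g-2+\#T_1^{-1}\{0,1,\infty\}\le 2g-2+3h+3\deg(T_1)/\ell.
$$
So $\deg T_1$ is bounded independently of $\ell\ge6$. For large $\ell$, congruences modulo $\ell$ between bounded integers are equalities; we use this below.

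Let $v$ be a pole of $t$, of order $m$. Both $-p^jv(T_1)$ and $-p^jv(T_1-1)$ are congruent to $m$. Hence $v(T_1)=v(T_1-1)=-a$ for some $a\ne0$, and necessarily $a>0$. It follows that
$$
m\,\dv(T_1)=a\,\dv(t),\qquad m\,\dv(T_1-1)=a\,\dv(t-1).
$$
Let $m',a'$ be obtained from $m,a$ by removing their greatest common divisor. Logarithmic differentiation gives
$$
m'\frac{dT_1}{T_1}=a'\frac{dt}{t},\qquad m'\frac{dT_1}{T_1-1}=a'\frac{dt}{t-1}.
$$
Since $dT_1$ and $dt$ are non-zero, $p$ divides neither $m'$ nor $a'$. Dividing one equation by the other gives $T_1=t$.

Thus $\ell\mid m(p^j-1)$. Therefore $\gcd(p^j-1,Q-1)\ge\ell/h>\sqrt Q$, which forces $p^j$ to be a power of $Q$.
\end{proof}

\section{Digit equations}

\subsection{Definitions}
A \emph{digit equation} in base $q$ is an equation \eqref{EqnDigit} with $\Delta\subseteq\{0,\dots,q-1\}$ and $b,B_d\in k[t]$. Let $\gamma\ge1$. We say that the equation has \emph{weight at most $\gamma$} if
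$$
\Delta\subseteq\{0,\dots,\gamma\}\qquad\mbox{and}\qquad\sum_{i\ge0}\max_\beta\beta^{(i)}\le\gamma,
$$
where $\beta$ runs through the exponents of all the $B_d$. We say that $b$ is \emph{$\gamma$-small} if all digits of its exponents are at most $\gamma$.

Define $\Phi(X)=\sum_{d\in\Delta}B_d\Lambda_d(X)$. Call $X\in E$ \emph{legal} if $\Lambda_d(X)=0$ for all $d\notin\Delta$. For a polynomial, this means that every exponent has its last digit in $\Delta$. The formulas $X=\sum t^dx_d^q$ and $x_d=\Lambda_d(X)$ identify the solutions of \eqref{EqnDigit} with the legal solutions of
$$
X=b+\Phi(X).
$$

\subsection{Solutions are polynomials}

\begin{proposition}\label{PropPoly}
There is a constant $C_0\ge4$, depending only on $E$ and $t$, with the following property. If a digit equation has weight at most $\gamma$, $b$ is $\gamma$-small, and $q\ge C_0\gamma$, then all its solutions in $E$ lie in $k[t]$.
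\end{proposition}
\begin{proof}
With $c$ as in Lemma \ref{LemmaCartier}, put $m_0=2c+3$, $m_1=m_0+2\gamma h$ and $M=m_1\cdot\#R$. Choose $C_0$ so that $q\ge C_0\gamma$ implies $q>4M$. Let $X=\sum t^dx_d^q$ be a solution.

\emph{Step 1: There are no poles outside $R$.} At a place $v\notin R$ there is a local parameter $t-\alpha$ with $\alpha\in k$. Suppose that the largest order of a pole of the $x_d$ at $v$ is $m\ge1$. Let $c_d$ be the coefficient of $(t-\alpha)^{-m}$ in $x_d$. Then
$$
(t-\alpha)^{mq}X\equiv\sum_{d\in\Delta}c_d^qt^d\pmod{(t-\alpha)^q}.
$$
The sum is a non-zero polynomial of degree at most $q-2$. So $X$ has a pole of order at least $mq-q+2>m$. This contradicts $X=b+\sum B_dx_d$. Hence $X\in\mathcal L(m)$ for some $m$.

\emph{Step 2: Iteration.} For $e\in\N$ and $Z\in E$, the element $\Phi(t^eZ)$ is a sum of terms $t^{\lfloor e/q\rfloor+\beta}Z'$. Here $\beta$ is an exponent of some $B_d$, and $Z'$ is a constant multiple of $\Lambda_d(t^{e^{(0)}}Z)$. We iterate this rule, starting either from $e=0$ and $Z=X$, or from a monomial of $b$ with $Z$ constant.

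By the hypotheses on the weight and on $b$, no carries occur and all digits of $e$ remain at most $2\gamma$. By Lemma \ref{LemmaCartier}, $Z\in\mathcal L(m)$ then implies $Z'\in\mathcal L((m+2\gamma h)/q+c)$. So the factors $Z$ eventually enter $\mathcal L(m_0)$, and they do not leave it. Now
$$
X=b+\Phi b+\dots+\Phi^{j-1}b+\Phi^jX
$$
for every $j$. Taking $j$ large, we see that $X$ is a finite sum of terms $t^eZ$ with $Z\in\mathcal L(m_0)$ and all digits of $e$ at most $2\gamma$.

\emph{Step 3: Comparison.} Put $\mathcal L=\mathcal L(m_1)$. Separating the two lowest digits, we can write
$$
X=\sum_e\sum_{i=0}^{2\gamma}Z_{e,i}\,t^{qi}\,t^{q^2e},\qquad Z_{e,i}\in\mathcal L.
$$
Applying $\Lambda_d$ gives $x_d=\sum_ey_{e,d}t^{qe}$, where $y_{e,d}=\sum_it^i\Lambda_d(Z_{e,i})\in\mathcal L$. Therefore we also have
$$
X=\sum_e\sum_{d\in\Delta}t^d\,y_{e,d}^q\,t^{q^2e}.
$$
Let $v$ be a pole of $t$, and choose a basis of $\mathcal L$ whose members have distinct valuations at $v$. These valuations lie in $[-M,M]$, and $q>4M$. So the products $z\,z'^q\,t^{q^2e}$, with $z,z'$ in the basis and $e\in\N$, have distinct valuations. Writing $\mathcal L^q=\{z^q:z\in\mathcal L\}$, we conclude that multiplication
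$$
\mathcal L\otimes_k\mathcal L^q\otimes_kk[t^{q^2}]\to E
$$
is injective. Hence $\sum_iZ_{e,i}\otimes t^{qi}=\sum_dt^d\otimes y_{e,d}^q$ for each $e$. The $t^{qi}$ are linearly independent, so each $Z_{e,i}$ is in the span of the $t^d$. Thus $X\in k[t]$, and $x_d=\Lambda_d(X)\in k[t]$.
\end{proof}

\subsection{Paths}
We attach to a digit equation a directed graph with vertex set $\N$. If $e$ has last digit $d\in\Delta$, there is an arrow
$$
e\longrightarrow\lfloor e/q\rfloor+\beta
$$
for each exponent $\beta$ of $B_d$. There are no other arrows. The arrows from $e$ lead exactly to the exponents of $\Phi(t^e)$.

We picture a path as a head moving along a tape. Initially the digit $e^{(i)}$ of the starting vertex is in cell $i$, and the head is in cell $0$. When the head leaves cell $j$ along an arrow $\beta$, it adds $\beta^{(i)}$ to cell $j+1+i$ for each $i$. The current vertex is the number written on the tape from the head onwards.

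For the rest of this section, the equation has weight at most $\gamma$, and $q\ge C_0\gamma$.

\begin{lemma}[Cycles]\label{LemmaCycle}
Unroll a cycle into a periodic path on a tape indexed by $\Z$. At each moment, the content of each cell from the head onwards is exactly the sum of what earlier arrows added to it.
\end{lemma}
\begin{proof}
Let the path be $e_j=\lfloor e_{j-1}/q\rfloor+\beta_j$ for $j\in\Z$, and put $e'_j=\sum_{i\le j}\lfloor\beta_i/q^{j-i}\rfloor$. We must show that $e_j=e_j'$. The sum defining $e_j'$ has no carries, and its digits are at most $\gamma$. So $e'_j$ satisfies the same recurrence as $e_j$. The last digit of $e_j$ is also at most $\gamma$. Hence the periodic sequence of integers $\epsilon_j=e_j-e'_j$ satisfies $q|\epsilon_{j+1}|\le|\epsilon_j|+\gamma$. As $\gamma<q-1$, it is zero.
\end{proof}

\begin{lemma}[Solving a digit equation]\label{LemmaSolve}
Suppose that the paths starting at the exponents of $b$ have bounded length, and put $X_0=\sum_{j\ge0}\Phi^jb\in k[t]$.
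\begin{itemize}
\item[(i)] If $X_0$ is legal, it gives a solution of \eqref{EqnDigit}.
\item[(ii)] If the graph has no cycles, then \eqref{EqnDigit} has at most one solution in $E$.
\item[(iii)] If $b$ is $\gamma$-small, every solution in $E$ has the form $X_0+Y$, where $Y\in k[t]$ and each exponent of $Y$ can be reached from a cycle.
\end{itemize}
\end{lemma}
\begin{proof}
We have $X_0=b+\Phi X_0$, which proves (i). If a polynomial satisfies $Y=\Phi Y$, each of its finitely many exponents receives an arrow from one of its exponents. So each can be reached from a cycle. Now (iii) follows from Proposition \ref{PropPoly}. For (ii), the difference of two solutions solves the equation with $b=0$. By Proposition \ref{PropPoly} it is a polynomial, and so it is zero.
\end{proof}

\section{Undecidability in four unknowns}

Let $\mathcal M$ be a Turing machine. We construct from $\mathcal M$, effectively, an equation that is solvable over $K$ if and only if $\mathcal M$ halts on the empty input.

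\subsection{A recurrence with two arguments}
Take a deterministic machine which, on a tape of $N$ cells, simulates $\mathcal M$ for at most $N$ steps. It accepts if $\mathcal M$ halts, and it rejects if it runs out of time or space. It always stops, and it accepts for all large $N$ if $\mathcal M$ halts and for no $N$ otherwise.

Let $N=2m$ with $m=2n+2$ and $n\ge0$. Group the sequence \eqref{EqnRec} into pairs, adding a parity bit:
$$
\pi_i=(\tau_{2i-2},\tau_{2i-1},i\bmod2)\in\Pi:=\Sigma^2\times\Z/2\Z\qquad(i\ge0).
$$
Consecutive terms are different. The terms $\pi_0,\pi_1,\pi_2$ do not depend on $n$, and $\pi_2,\dots,\pi_m$ alternate between two fixed symbols.

Call a pair $(a,a')$ of distinct elements of $\Pi$ \emph{accepting} if it contains the accepting state. Otherwise call it \emph{rejecting} if it contains the rejecting state, and \emph{ordinary} if it does not. By \eqref{EqnRec}, there is a $\Pi$-valued function $f$ on ordinary pairs, independent of $n$, with
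$$
\pi_{i+m}=f(\pi_{i-1},\pi_i)\qquad(i\ge1)
$$
up to the first $i$ for which $(\pi_{i-1},\pi_i)$ is not ordinary. We say that $n$ is \emph{accepted} if that pair is accepting. Some $n$ is accepted if and only if $\mathcal M$ halts.

\subsection{An equation with three digits}
Assign distinct powers of two $o(a)$ to the symbols $a\in\Pi$, and put $L=2+\max o(a)$. The \emph{gaps}
$$
g(a,a')=L+o(a')-o(a)\qquad(a\ne a')
$$
are pairwise distinct and lie in $[3,2L-3]$. Put $\kappa=10L+1$ and $D=mL\ge2L$. We will represent $\pi_i$ by a mark in the cell
$$
c_i=iL+o(\pi_i)-o(\pi_0).
$$
The distance $c_i-c_{i-1}=g(\pi_{i-1},\pi_i)$ then determines the pair $(\pi_{i-1},\pi_i)$.

A \emph{guess} is a pair $(a,a')$ that is ordinary or rejecting. Writing $g=g(a,a')$, we give it the exponent
$$
\beta(a,a')=\begin{cases}
q^{g-1}+q^D\left(\kappa(1+q+\dots+q^{g-1})+q^{L+o(f(a,a'))-o(a)-1}\right)&\mbox{if it is ordinary,}\\
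q^{g-1}+3q^g&\mbox{if it is rejecting.}
\end{cases}
$$
Let $B=\sum t^{\beta(a,a')}$, summed over all guesses, and let
$$
e_0=\kappa+2+\kappa(q+\dots+q^D)+q^{c_1}+\dots+q^{c_m}.
$$
For $\xi\in k^\times$, consider the digit equation
\begin{equation}\label{EqnThree}
t^\kappa x^q+t^{\kappa+1}y^q+t^{\kappa+2}z^q=\xi t^{e_0}+x+Bz.
\end{equation}
It has weight at most $\gamma=6L+2L(\kappa+1)$, and $\xi t^{e_0}$ is $\gamma$-small. Note that $\gamma$ depends on neither $q$ nor $n$. We assume $q\ge C_0\gamma$.

On the tape, the equation acts as follows. On reading $\kappa$ the head moves on and writes nothing. On reading $\kappa+1$ the path ends. On reading $\kappa+2$ in a cell $c$, the head makes a guess with some gap $g$ and adds a \emph{probe} $1$ to cell $c+g$. An ordinary guess also adds a \emph{background} $\kappa$ to each of the cells $c+D+1,\dots,c+D+g$, and a \emph{mark} $1$ to the cell $c+D+L+o(f(a,a'))-o(a)$. A rejecting guess instead adds $3$ to the cell $c+g+1$.

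The probe tests the guess against the tape.

\begin{lemma}[Wrong guesses die]\label{LemmaGuess}
Suppose that the cells $c,c+1,\dots,c+g$ contain $\kappa+2,\kappa,\dots,\kappa,\kappa+1$, where $g<2L$ and the head is in cell $c$. After a guess with gap $g$, the head reads $\kappa$ until it reads $\kappa+2$ in cell $c+g$. After a guess with gap $g'\ne g$, it reads $\kappa$ until it reads $\kappa+1$, and the path ends.
\end{lemma}
\begin{proof}
A guess with gap $g'$ adds nothing to the cells up to $c+\min(g,g')$, except possibly its probe. The last of these cells contains $\kappa+2$ if $g'=g$, and $\kappa+1$ otherwise.
\end{proof}

\begin{lemma}[Cycles are harmless]\label{LemmaHarmless}
Every vertex that can be reached from a cycle has last digit $\kappa$, $\kappa+1$ or $\kappa+2$.
\end{lemma}
\begin{proof}
Unroll the cycle. By Lemma \ref{LemmaCycle}, each cell is read with content $\kappa j+w$, where $j$ is the number of guesses that gave it a background and $w$ is the sum of all other contributions. A cell receives at most $2L$ probes, $2L$ marks and $2L$ contributions equal to $3$. Thus $w\le10L<\kappa$. The digit read is $\kappa$ or $\kappa+2$, so $j=1$ and $w\in\{0,2\}$.

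It follows that all guesses on the cycle are ordinary, and that their backgrounds partition the tape. So a guess in cell $c$ with gap $g$ is followed by the next guess exactly in cell $c+g$. From the guess in cell $c$ until the head reaches $c+g$, only the probe is added to the cells up to $c+g$. Hence the hypothesis of Lemma \ref{LemmaGuess} holds at each guess on the cycle. A path can leave the cycle only by making a different guess, which has a different gap. It then reads only $\kappa$ and $\kappa+1$.
\end{proof}

\begin{proposition}\label{PropThree}
If $n$ is accepted and $\xi=1$, then \eqref{EqnThree} has a solution in $\F_p[t]$. If $n$ is not accepted, then \eqref{EqnThree} has no solution in $E$, for any $\xi\in k^\times$.
\end{proposition}
\begin{proof}
Consider the following \emph{position $i$}. The head is in cell $c_{i-1}$, which contains $\kappa+2$. The next $D$ cells have background $\kappa$, there are marks in the cells $c_i,\dots,c_{i+m-1}$, and nothing else lies ahead. The vertex $e_0$ is position $1$.

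In position $i$, Lemma \ref{LemmaGuess} applies with $g=g(\pi_{i-1},\pi_i)$. So every guess other than $(\pi_{i-1},\pi_i)$ leads to a path that ends with $\kappa+1$. There are three cases.

Suppose that $(\pi_{i-1},\pi_i)$ is ordinary. The correct guess extends the background to the cell $c_i+D$. It puts a mark in the cell
$$
c_{i-1}+D+L+o(\pi_{i+m})-o(\pi_{i-1})=c_{i+m}.
$$
So it leads to position $i+1$.

Suppose that the pair is accepting. Then there is no correct guess, and all paths end with $\kappa+1$.

Suppose that the pair is rejecting. The correct guess leads to the cell $c_i$, where another guess is made. After any such guess the head reads $\kappa+3$ in cell $c_i+1$, and the path ends. Different guesses in cell $c_i$ lead to different vertices. Each of these is reached from $e_0$ by exactly one path.

Thus the paths from $e_0$ have bounded length. If $n$ is accepted, $X_0$ is legal, and Lemma \ref{LemmaSolve}(i) gives the solution. Otherwise $X_0$ has an exponent with last digit $\kappa+3$. By Lemmas \ref{LemmaSolve}(iii) and \ref{LemmaHarmless}, this exponent would survive in any solution, contradicting legality.
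\end{proof}

\subsection{The threefold}

\begin{proof}[Proof of Theorem \ref{ThmFour}]
Put $Q=q^{2L}$ and $\ell=Q-1$. Choose $q\ge C_0\gamma$ so large that Lemma \ref{LemmaFermat} applies with $\mu=1$. Since $E$ and $t$ are fixed, $q$ can be computed from $\mathcal M$. Let $u=1+Q+\dots+Q^{n-1}$. We have $D=2L(n+1)$, and $c_{i+2}=c_i+2L$ for $2\le i\le m-2$. Therefore
$$
e_0=A_1+A_2u,\qquad q^D=Q(1+\ell u),
$$
where $A_1,A_2\in\N$ are computable from $\mathcal M$ and independent of $n$.

Put $b(U)=t^{A_1}U^{A_2}$. Let $B(U)\in\F_p[t][U]$ be obtained from the defining formula of $B$ by replacing $t^{q^D}$ with $(tU^\ell)^Q$. These polynomials do not depend on $n$. Consider the variety $\mathcal X\subseteq\A^5$ defined by
\begin{equation}\label{EqnX}
\begin{aligned}
tU^\ell-(t-1)V^\ell&=1,\\
t^\kappa x^q+t^{\kappa+1}y^q+t^{\kappa+2}z^q&=b(U)+x+B(U)z.
\end{aligned}
\end{equation}
By Lemma \ref{LemmaFermat}, the first equation forces $U=\zeta t^u$ for some $n\ge0$ and some $\zeta$ with $\zeta^\ell=1$. Every $n$ occurs over $\F_p(t)$, with $\zeta=1$. The second equation is then \eqref{EqnThree} with $\xi=\zeta^{A_2}$. By Proposition \ref{PropThree}, $\mathcal X(K)\ne\emptyset$ if and only if $\mathcal M$ halts.

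Over $\F_p(t^{1/q})$, replace $y$ by the coordinate $w=t^{\kappa/q}x+t^{(\kappa+1)/q}y+t^{(\kappa+2)/q}z$. The second equation becomes $x=w^q-b(U)-B(U)z$. So $\mathcal X$ becomes the product of the curve \eqref{EqnFermat} and $\A^2$. In particular, it is a smooth, geometrically integral threefold. This proves (ii).

For (i), rewrite \eqref{EqnX} as $V^\ell=R_1(U)$ and $y^q=R_2(U,x,z)$, where $R_1,R_2$ are polynomials over $\F_p(t)$. Consider the single equation
$$
\bigl(W^q-R_2(U,x,z)\bigr)^\ell=R_1(U)^q
$$
in the four unknowns $U,x,z,W$. A point of $\mathcal X(K)$ gives a solution with $W=V+y$. Conversely, take a solution in $K$. As $\gcd(\ell,q)=1$, there is $V\in K$ with $V^q=W^q-R_2$ and $V^\ell=R_1$. Then $y=W-V$ satisfies $y^q=R_2$, and we get a point of $\mathcal X(K)$. Clearing denominators finishes the proof.
\end{proof}

\section{The single-fold DPRM property}

In this section $K$ is infinite and finitely generated. We take $k_1=\F_p$ in Section \ref{SecFields}. A set is \emph{single-fold} if it has a definition as in Theorem \ref{ThmSingle}. We may use systems of equations, because $A^p-tA'^p=0$ holds in $K$ only if $A=A'=0$. Single-fold conditions can be conjoined. A variable can be existentially quantified whenever its value is determined by the remaining ones.

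Let $k_0$ be the finite field of elements of $K$ that are algebraic over $\F_p$, and put $\mu=\#k_0-1$. We call $q$ \emph{admissible} if $q=(\#k_0)^e$ with $e\equiv1\bmod\mu$. Then $\ell=(q-1)/\mu$ is prime to $\mu$, so $K$ has no non-trivial $\ell$-th root of unity.

\begin{lemma}\label{LemmaSync}
For all large admissible $q$, the following sets are single-fold:
$$
\{(t^{q^n},t^{\mu(1+q+\dots+q^{n-1})}):n\ge0\},\qquad\{(t^{q^n},t_\nu^{q^n}):n\ge0\}\quad(1\le\nu\le s).
$$
\end{lemma}
\begin{proof}
By Lemma \ref{LemmaFermat} with $Q=q$, the curve \eqref{EqnFermat} has exactly one $K$-point for each $n$. This gives the first set, and the second one for $\nu=1$. For $\nu\ge2$, the elements $t_\nu$ and $t+t_\nu$ also belong to separating transcendence bases. So their sets of $q^n$-th powers are single-fold as well. The equation $t^{q^n}+t_\nu^{q^{n'}}=(t+t_\nu)^{q^{n''}}$ forces $n=n'=n''$.
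\end{proof}

\subsection{Polynomials whose exponents have small digits}
Let $\mathcal W$ be the $\F_p$-vector space with basis the words over $\{1,\dots,6\}$. For a word $w=w_0w_1\cdots$, put $[w]=\sum w_iq^i$. For $f=\sum a_ww\in\mathcal W$, put
$$
f(q)=\sum a_wt^{[w]}\in\F_p[t].
$$
The map $f\mapsto f(q)$ is injective for $q\ge7$.

We allow a branch of a Turing machine to \emph{freeze}: the head disappears, and the row is repeated forever. This is compatible with \eqref{EqnRec}.

\begin{lemma}\label{LemmaMachine}
Let $\mathcal R\subseteq\mathcal W$ be listable. There is a non-deterministic machine as in Section \ref{SecTM} with the following properties.
\begin{itemize}
\item[(i)] For each tape length $N$, at most one branch halts, and it does so with the head in the first cell. If there is such a branch, we call $N$ \emph{good}.
\item[(ii)] When this branch halts, every other branch has frozen with a row $w0\cdots0$, where $w$ is a word over $\{1,\dots,6\}$. Let $f_N\in\mathcal W$ be the sum of these words.
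\item[(iii)] The map $N\mapsto f_N$ is a bijection from the good lengths onto $\mathcal R$.
\end{itemize}
\end{lemma}
\begin{proof}
Run a deterministic program that lists $\mathcal R$ without repetitions. It writes each element as a list of words, repeated according to their coefficients. After writing an element, it makes an excursion to the first cell that it has never visited. On an unbounded tape, the $i$-th excursion ends in a cell number $N_i$, and $N_1<N_2<\cdots$.

On a tape of length $N$, follow this program until it first visits the last cell. If that visit is not the end of an excursion, loop forever. Otherwise $N=N_i$, and the $i$-th element is on the tape. For each word in its list, split off a branch that erases everything else, moves the word to the left end and freezes. This takes $O(N^2)$ steps. The main branch waits longer than that, using a counter on a spare track. It then returns to the first cell and halts.
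\end{proof}

\begin{proposition}\label{PropWords}
Let $\mathcal R\subseteq\mathcal W$ be listable. For all large admissible $q$, the set $\{f(q):f\in\mathcal R\}$ is single-fold over $K$.
\end{proposition}
\begin{proof}
Take the machine of Lemma \ref{LemmaMachine} and its recurrence \eqref{EqnRec}. Identify $\Sigma$ with $\{0,\dots,\sigma-1\}$, so that the blank and the letters $1,\dots,6$ keep their names. Write $\langle a,a',a''\rangle=\sigma^2a+\sigma a'+a''$, and fix a multiple $\kappa\ge\sigma^3$ of $\mu$. For $N\ge1$ and $H\ge0$, consider the digit equation with
\begin{align*}
\Delta&=\{d,\ \kappa+d:0\le d<\sigma^3\},\\
B_d&=0\quad(d<\sigma^3),\\
B_{\kappa+\langle a,a',a''\rangle}&=\sum_{\tau\in F(a,a',a'')}t^{\langle a',a'',0\rangle}\bigl(t^{q^{N-1}}\bigr)^\tau,\\
b&=t^{\langle0,\#,\iota\rangle+\kappa(1+q+\dots+q^{H-1})}.
\end{align*}
It has weight at most $2\kappa$. We take $q$ admissible, at least $2\kappa C_0$, and large enough for Lemma \ref{LemmaSync}. By that lemma, the pairs $(t^{q^{N-1}},b)$ form a single-fold set. So we may treat them as unknowns.

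The arrows add less than $\kappa$ in total to any cell, whereas they start only at vertices with last digit at least $\kappa$. By Lemma \ref{LemmaCycle}, there are no cycles.

The paths from the exponent of $b$ correspond to the initial segments of the sequences \eqref{EqnRec}. Indeed, by induction, cell $j$ is read with content $\kappa+\langle\tau_{j-2},\tau_{j-1},\tau_j\rangle$ if $j<H$. The arrow that leaves it adds $\langle\tau_{j-1},\tau_j,0\rangle$ to cell $j+1$, and $\tau_{j+N}$ to cell $j+N$. Cell $H$ is read with content $\langle\tau_{H-2},\tau_{H-1},\tau_H\rangle$, and the path ends there at the latest. By Lemma \ref{LemmaSolve}, the equation has exactly one solution in $K$ for each $(N,H)$. It satisfies
$$
x_{\langle a,a',a''\rangle}=\sum t^{[\tau_{H+1}\cdots\tau_{H+N-1}]},
$$
where the sum is over all segments $\tau_{-2},\dots,\tau_{H+N-1}$ obeying \eqref{EqnRec} with $(\tau_{H-2},\tau_{H-1},\tau_H)=(a,a',a'')$.

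We add two equations, in new variables $W$ and $G$:
$$
W\cdot\sum_{a,a'}\ \sum_{a''\text{ halting}}x_{\langle a,a',a''\rangle}=1,\qquad
G=\sum_{a,a'}\ \sum_{a''=0}^6t^{a''}x_{\langle a,a',a''\rangle}^q.
$$
The first is solvable exactly when $N$ is good and $H$ is the index at which the halting symbol occurs. In that case $W$ is unique. Moreover, $\tau_H\cdots\tau_{H+N-1}$ is then a complete row on every branch, so the second equation says that $G=f_N(q)$. Finally, $G$ determines $N$ by Lemma \ref{LemmaMachine}(iii), and $N$ determines $H$. Thus all auxiliary variables are determined by $G$.
\end{proof}

\subsection{Arbitrary polynomials}
We obtain arbitrary exponents by writing each digit in unary and adding up the pieces.

\begin{proposition}\label{PropDense}
Every listable set $S\subseteq\F_p[t_1,\dots,t_s]$ is single-fold over $K$.
\end{proposition}
\begin{proof}
\emph{Step 1: Encoding.} Let $q\ge7$ be an integer and $Z=\sum a_{\bf i}t_1^{i_1}\cdots t_s^{i_s}\in S$. Let $\lambda\ge1$ be minimal such that all exponents in $Z$ are less than $q^\lambda$. Put $C=s(q-1)$. Write each $j\in\{0,\dots,C-1\}$ as $j=(\nu_j-1)(q-1)+\rho_j$ with $0\le\rho_j\le q-2$.

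For a multi-index ${\bf i}$, let the $j$-th \emph{block} be the word of length $\lambda$ whose letter in position $n$, for $0\le n<\lambda$, is $5$ if $i_{\nu_j}^{(n)}>\rho_j$ and is $3$ otherwise. Thus the digit $i_\nu^{(n)}$ is the number of blocks with $\nu_j=\nu$ that have a $5$ in position $n$. Let $w({\bf i})$ be the concatenation of the $C$ blocks, each followed by the letter $6$.

Put $D_j=(C-j)(\lambda+1)$. Using exponents to denote repetition of letters, define
$$
f_j=1^{D_j-1}\quad(0\le j<C),\qquad f_C=\sum a_{\bf i}w({\bf i}),\qquad u_{q,j}=1^q2^{j+1}3.
$$
Let $f_{q,Z}=\sum_{j=0}^Cu_{q,j}f_j\in\mathcal W$, where the products are concatenations. The set
$$
\mathcal R=\{f_{q,Z}:q\ge7,\ Z\in S\}
$$
is listable, and it does not depend on a choice of base. Now fix an admissible $q\ge6C_0$ that is large enough for Proposition \ref{PropWords}, applied to $\mathcal R$, and for Lemma \ref{LemmaSync}.

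\emph{Step 2: Extracting the components.} We impose the single-fold condition $G\in\{f(q):f\in\mathcal R\}$, together with
$$
G=\sum_{j=0}^Ct^{[u_{q,j}]}\,Y_j^{q^{|u_{q,j}|}},
$$
where $|u|$ is the length of $u$. No word $u_{q',j}$ is a prefix of another, and $E=\bigoplus_{e<q^n}t^eE^{q^n}$ for each $n$. So for $G=f_{q',Z}(q)$ this equation is solvable exactly when $q'=q$. Its unique solution is then $Y_j=f_j(q)$.

For $j<C$ we have $tY_j^{q-1}=t^{q^{D_j-1}}$. By Lemma \ref{LemmaSync}, we can therefore introduce the elements
$$
\theta_j=t_{\nu_j}^{q^{D_j-1}}
$$
in a single-fold way. Each $\theta_j$ is either a power of $t$ or an element of $k$.

\emph{Step 3: Decoding.} Put $G_0=Y_C$, and impose for $0\le j<C$ the digit equation
\begin{equation}\label{EqnDecode}
t^3x_j^q+t^5y_j^q+t^6G_{j+1}^q=G_j+x_j+\theta_jy_j
\end{equation}
in the unknowns $x_j,y_j,G_{j+1}$. It has weight at most $6$. Its arrows add at most $1$ to any cell, so there are no cycles by Lemma \ref{LemmaCycle}. By Lemma \ref{LemmaSolve}(ii), it has at most one solution when $G_j\in k[t]$.

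To find the solution, follow one monomial $t^{[w({\bf i})]}$ of $G_0$. Equation $j$ reads the $j$-th block, multiplying by $\theta_j$ at each letter $5$. It then reads the letter $6$ and passes the resulting monomial to $G_{j+1}$. Reading a letter means dividing by the corresponding power of $t$ and taking a $q$-th root.

Consider a factor $\theta_j$ introduced at position $n$ of block $j$. Exactly $D_j-1-n$ letters of $w({\bf i})$ remain to be read. So this factor is a $q$-th power at each remaining step, and it does not affect the digits that are read. At the end it has become $t_{\nu_j}^{q^n}$.

By induction on $j$, the sums $X_0$ of Lemma \ref{LemmaSolve} are therefore legal, and the solutions of \eqref{EqnDecode} lie in $\F_p[t_1,\dots,t_s]$. The monomial $t^{[w({\bf i})]}$ of $G_0$ contributes $t_1^{i_1}\cdots t_s^{i_s}$ to $G_C$. Hence $G_C=Z$.

The system we have built has exactly one solution for each $Z\in S$, and this solution has $G_C=Z$. It has no other solutions. So it is a single-fold definition of $S$ in the variable $G_C$.
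\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmSingle}]
Fix a basis $\omega_1,\dots,\omega_n$ of $K$ over $\F_p(t_1,\dots,t_s)$. Each ${\bf a}\in K^r$ has a representation
\begin{equation}\label{EqnCoord}
g_0a_i=\sum_{j=1}^ng_{(i-1)n+j}\,\omega_j\qquad(1\le i\le r)
\end{equation}
with $g_0,\dots,g_{rn}\in\F_p[t_1,\dots,t_s]$ and $g_0\ne0$. We make it unique by requiring the $g_j$ to have no common factor and $g_0$ to be monic for the lexicographic order. Fix a power $Q>rn$ of $p$ and put
\begin{equation}\label{EqnPack}
Z({\bf a})=\sum_{j=0}^{rn}t^jg_j^Q.
\end{equation}
The map ${\bf a}\mapsto Z({\bf a})$ is computable and injective. By Proposition \ref{PropDense}, the set $Z(S)$ is single-fold. Given $Z\in Z(S)$, equation \eqref{EqnPack} has a unique solution $(g_j)$ in $K$, and then \eqref{EqnCoord} determines ${\bf a}$. So the condition $Z\in Z(S)$, together with these equations, is a single-fold definition of $S$.
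\end{proof}

\subsection{Consequences}

\begin{corollary}[A universal single-fold equation]
Let $K$ be an infinite finitely generated field of positive characteristic. The number $m$ in Theorem \ref{ThmSingle} can be taken to depend only on $K$. Solvability over $K$ of equations in $m$ unknowns is undecidable even under the promise that there is at most one solution.
\end{corollary}
\begin{proof}
Let $S_0,S_1,\dots$ be an effective enumeration of the listable subsets of $K$. Apply Theorem \ref{ThmSingle} to the set $\{(t^n,a):a\in S_n\}$. Specializing the first coordinate gives all listable subsets of $K$. Subsets of $K^r$ are reduced to these by the injective polynomial map ${\bf a}\mapsto\sum_{i=1}^rt^{i-1}a_i^{p^r}$. For the last assertion, take an undecidable $S_n$.
\end{proof}

Over a global function field, define the height of an affine point as the largest degree of the polar divisor of a coordinate.

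\begin{corollary}[Arbitrarily sparse rational points]\label{CoroSlow}
Let $K$ be a global function field, and let $\varphi:\N\to\N$ be computable, non-decreasing and unbounded. There is an affine variety over $K$ with infinitely many rational points, at most $\varphi(n)$ of which have height at most $n$, for every $n$.
\end{corollary}
\begin{proof}
Choose a computable sequence $n_1<n_2<\cdots$ with $\varphi(n_i)\ge i$. Apply Theorem \ref{ThmSingle} to $\{t^{n_i}:i\ge1\}$. The hypersurface $P=0$ has exactly one rational point for each $i$, and that point has height at least $n_i$.
\end{proof}

\subsection{Final questions}
Our method does not reach dimension two, and it depends on Frobenius throughout. We leave the following questions open.

\begin{question}
Is the existence of a rational point on a surface over $\F_p(t)$ decidable?
\end{question}

\begin{question}
Is there a variety $X$ over $\Q$ and a regular function that maps $X(\Q)$ onto $\Z$ with finite fibres?
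\end{question}

\end{document}
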